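\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}

\begin{document}
\title{A finite maximal code with no positive factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite maximal code over an alphabet $A$. Sch\"utzenberger's factorization conjecture asserts that $\ul X-1=\ul P(\ul A-1)\ul S$ for some finite sets of words $P$ and $S$. We disprove this conjecture by an explicit construction, over every alphabet with at least two letters. We also prove that Shor's code, the classical candidate for producing a counterexample, is not contained in any finite maximal code.
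\end{abstract}

\maketitle

\section{\bf Introduction}

Let $A$ be a finite alphabet, let $A^*$ be the monoid of words over $A$, and let $\eps$ and $|w|$ denote the empty word and the length of a word $w$. For $X\subset A^*$, we write $X^*$ for the submonoid generated by $X$. A set $X$ of nonempty words is a \emph{code} if each word of $X^*$ is a product of words of $X$ in only one way. A code is \emph{maximal} if no other code over $A$ contains it, and \emph{complete} if every word occurs as a factor of some word of $X^*$. Our general reference for codes is \cite{BPR}.

For a set $X$ of words, let $\ul X$ be the formal sum of its elements. If $X$ is finite, then $\ul X$ lies in the ring $\Z\langle A\rangle$ of polynomials in the noncommuting variables $A$. The simplest finite maximal codes are the finite maximal prefix codes. They satisfy $\ul X-1=\ul P(\ul A-1)$, where $P$ is the set of proper prefixes of words of $X$, and suffix codes satisfy the mirror identity. The following notion covers both cases.

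\begin{de}\label{de:fact}
A finite code $X\subset A^*$ is \emph{factorizing} (or has a \emph{positive factorization}) if there are finite sets $P,S\subset A^*$ such that
\begin{equation}\label{eq:fact}
\ul X-1=\ul P\,(\ul A-1)\,\ul S .
\end{equation}
\end{de}

Every factorizing code is maximal. The converse is the \emph{factorization conjecture}, which grew out of the work of Sch\"utzenberger in the 1960s, see \cite{Sch} and \cite[Chapter 14]{BPR}. For codes over $\{a,b\}$ whose words contain the letter $b$ at most $k$ times, it was proved by Restivo \cite{Res} for $k=1$, by De Felice and Reutenauer \cite{DFR} for $k=2$, and by De Felice \cite{DF93} for $k=3$. The strongest general result is due to Reutenauer \cite{Reu}, who obtained \eqref{eq:fact} with coefficients of arbitrary sign.

\begin{thm}\cite{Reu}\label{th:Reu}
For every finite maximal code $X\subset A^*$, there are $P,S\in\Z\langle A\rangle$ such that $\ul X-1=P(\ul A-1)S$.
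\end{thm}

The question of signs is closely tied to tilings of cyclic groups. If $a^n\in X$, then the powers of $a$ in \eqref{eq:fact} give a tiling of $\{0,1,\ldots,n-1\}$, and such tilings were classified by Krasner and Ranulac \cite{KR}. On the other hand, Restivo, Salemi and Sportelli \cite{RSS} attached factorizations of the group $\Z_n$ to finite maximal codes. De Felice \cite{DF96} and Lam \cite{Lam} related factorizing codes to the factorizations of Haj\'os type. This approach was developed in \cite{ZS,Cor23}, and Cordero \cite{Cor23} found configurations modulo $n$ that are not of Haj\'os type. The difficulty is to realize a configuration of this kind inside a \emph{finite} maximal code. To our knowledge, the following question has remained open.

\medskip
{\bf (Qu 1):} Is every finite maximal code factorizing?
\medskip

There is a classical candidate for a negative answer. A factorizing code is \emph{commutatively prefix}: it can be turned into a prefix code by permuting the letters inside each of its words. Shor \cite{Shor} showed that
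\begin{equation}\label{eq:shor}
b\{\eps,a,a^7,a^{13},a^{14}\}\ \cup\ \{a^3,a^8\}b\{\eps,a^2,a^4,a^6\}\ \cup\ a^{11}b\{\eps,a,a^2\}
\end{equation}
is a code that is not commutatively prefix. Hence a finite maximal code containing it would refute the conjecture. Cordero \cite{Cor19} found arithmetic restrictions on such a code, but left its existence undecided.

\medskip
{\bf (Qu 2):} Is Shor's code \eqref{eq:shor} contained in a finite maximal code?
\medskip

We answer both questions. Part of our argument has a parallel in the work of Chen, Liu and Wang \cite{CLW} on Fourier bases of self-affine measures, which builds on Deng and Li \cite{DL}. In \cite[Lemma 3.5]{CLW}, a spectrum is cut along residue classes, the classes are sorted into groups, and one class is chosen freely from each group. Every nonempty outcome is again a spectrum, and a well chosen one is then fed back into the self-affine structure. We establish selection principles of this kind for tilings by words and for tilings of $\Z_n$. No result on spectral measures is needed.

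Our answer to {\bf (Qu 1)} is negative.

\begin{thm}\label{th:main}
Let $A$ be a finite alphabet containing two distinct letters $a$ and $b$, and let
\begin{equation}\label{eq:v}
v=ba^{18}\,(a^2ba^{10})^3\,a^{12}\,(a^2ba^{10})^3\,a^{21}ba^{18}.
\end{equation}
There is a finite maximal code over $A$ containing the six words
\begin{equation}\label{eq:six}
a^{36},\quad av,\quad a^2v,\quad a^6v,\quad ava^2,\quad a^2va^3,
\end{equation}
and no code containing these words is factorizing. In particular, the factorization conjecture is false.
\end{thm}

Thus negative coefficients cannot be avoided in Theorem \ref{th:Reu}. The code is given explicitly in \eqref{eq:X}, and the proof uses no machine computation. Our second main result shows that a counterexample cannot be obtained by completing Shor's code.

\begin{thm}\label{th:main2}
No finite maximal code contains the five words $b$, $ba$, $ba^7$, $a^3b$, $a^8b$. In particular, Shor's code is not contained in any finite maximal code.
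\end{thm}

Each of these theorems rests on a statement about tilings. To formulate the first one, let $A=\{a,b\}$ and $\omega=a^{12}ba^{10}$. We define four finite codes, each written in terms of the preceding one:
\begin{equation}\label{eq:tower}
\begin{gathered}
W=aA\cup bA^{10},\qquad Y=W\,(W\setminus\{ab\})\cup W^{10}ab,\qquad B=Y^3,\\
Z=\Delta\cup B\,(B^2\setminus\Delta),\qquad\text{where }\ \Delta=B^2\cap A^*\omega .
\end{gathered}
\end{equation}
The role of the self-affine measure is played by the set
\begin{equation}\label{eq:G}
G=Z^*\,(\{\eps\}\cup Y\cup Y^2).
\end{equation}
It is self-similar in the sense that, apart from finitely many words, it is the disjoint union of the sets $zG$ with $z\in Z$. The role of a spectrum is played by a \emph{tiling set}. By this we mean a finite set $T\subset A^*$ such that every sufficiently long word $w\in A^*\omega$ has exactly one decomposition $w=tg$ with $t\in T$ and $g\in G$.

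\begin{thm}\label{th:tiling}
There are tiling sets $T_1$ and $T_2$ with $\eps,a^2\in T_1$ and $\eps,a^3\in T_2$.
\end{thm}

The second statement concerns cyclic groups. We write $I\oplus J=\Z_n$ if each element of $\Z_n$ is uniquely of the form $i+j$ with $i\in I$ and $j\in J$. If $n$ is even and $J\subset\Z_n$, then $J_0$ and $J_1$ denote the sets of even and of odd elements of $J$.

\begin{thm}\label{th:cyclic}
Let $n$ be even, let $H$ be the Sylow $2$-subgroup of $\Z_n$, and let $I\oplus J=\Z_n$. After interchanging $I$ and $J$ if necessary, we have
$$I\oplus\bigl(J_0\cup(J_1+h)\bigr)=\Z_n\qquad\text{for every }h\in H.$$
\end{thm}

Let us indicate how the pieces fit together. The set $T_1$ comes from decoding a word through the successive codes in \eqref{eq:tower}. The real task is to find $T_2$. The word $\omega$ synchronizes $W$, and the words of $\Delta$ are recognized by their suffix $\omega$. Consequently, two decodings of the same word that start at different places agree on where the words of $\Delta$ end. This yields an invariant modulo $9$ (Lemma \ref{le:theta}). We cut two tiling sets along the values of this invariant and choose freely between them in each class (Lemma \ref{le:select}), which produces $T_2$. Inserting $T_1$ and $T_2$ into the self-similar decomposition of $G$ then gives the code of Theorem \ref{th:main}.

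Theorem \ref{th:cyclic} serves only as a tool for Theorem \ref{th:main2}. Its proof starts from the splitting of fibers introduced by {\L}aba and Londner (see \cite{LL}), and it should be compared with the recent work of Prajapati \cite{Pra} on the Coven--Meyerowitz conjecture. We prove it directly and make no claim of priority for it.

Section 2 collects the facts on codes and cyclic groups that we use. Theorems \ref{th:tiling} and \ref{th:cyclic} are proved in Section 3. Section 4 deduces Theorems \ref{th:main} and \ref{th:main2}, and ends with an example and an open question.

\section{\bf Preliminaries}

We begin with a classical theorem of Sch\"utzenberger, see \cite[Section 2.5]{BPR}.

\begin{thm}\label{th:complete}
A finite code is maximal if and only if it is complete.
\end{thm}

If $C$ is a finite code, then $C^*$ is a free monoid with basis $C$, so we may treat $C$ as an alphabet and speak of letters, prefixes and suffixes \emph{over $C$}. A finite set $D$ of nonempty words over $C$ is a \emph{complete suffix code over $C$} if every sufficiently long word over $C$ has exactly one suffix in $D$. We then write $S_D$ for the finite set of words over $C$ that have no suffix in $D$. Note that $\eps\in S_D$.

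\begin{lemma}\label{le:suffix}
Let $D$ be a complete suffix code over $C$.
\begin{enumerate}[(i)]
\item Every word of $C^*$ has a unique expression $sd_1\cdots d_k$ with $s\in S_D$, $k\geq0$ and $d_i\in D$. In particular, $D$ is a code.
\item If $u\in C^*$ and $d,ud\in D^*$, then $u\in D^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
No word over $C$ has two suffixes in $D$, so (i) follows by removing suffixes one at a time. For (ii), write $u=sd'$ with $s\in S_D$ and $d'\in D^*$. Then $ud=s(d'd)$, and the uniqueness in (i) gives $s=\eps$.
\end{proof}

The mirror statements hold for prefix codes. The next lemma provides synchronizing words for the first two codes in \eqref{eq:tower}.

\begin{lemma}\label{le:sync}
Let $c,d$ be distinct letters of an alphabet $C$.
\begin{enumerate}[(i)]
\item If $D=(C\setminus\{d\})C\cup dC^{10}$, then $C^*c^9dc^{10}\subset D^*$.
\item If $D=C(C\setminus\{d\})\cup C^{10}d$, then $c^{10}dc^9C^*\subset D^*$.
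\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (i), since (ii) is its mirror image. Every word with at least $11$ letters has a prefix in $D$, and words of $D$ have at most $11$ letters. So if we decode $uc^9dc^{10}$ from left to right, we find $uu'\in D^*$ for some prefix $u'$ of $c^9d$. If $u'=c^i$ with $i\leq8$, then the next two letters form a word of $D$, and we may append them to $u'$. Hence $uc^9\in D^*$ or $uc^9d\in D^*$. In the first case we append $dc^{10}\in D$, and in the second we append $(cc)^5\in D^*$.
\end{proof}

The following obstruction uses only the first steps of the classification in \cite{KR}. Arguments of this type go back to \cite{RSS,DF96,Lam}.

\begin{lemma}\label{le:obstruction}
Let $v$ be any word. A finite code containing the words \eqref{eq:six} is not factorizing.
\end{lemma}

\begin{proof}
Suppose that $X$ contains these words and satisfies \eqref{eq:fact}. Comparing constant terms gives $\eps\in P\cap S$. Inverting $1-\ul X=\ul P(1-\ul A)\ul S$ in the ring of formal series, we obtain $\ul{A^*}=\ul S\,\ul{X^*}\,\ul P$. Thus every word has exactly one decomposition $sxp$ with $s\in S$, $x\in X^*$ and $p\in P$. Now consider the identities
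$$a\cdot(av)=a^2v,\qquad (av)\cdot a^2=ava^2,\qquad a^4\cdot(a^2v)=a^6v,\qquad (a^2v)\cdot a^4=(a^2va^3)\cdot a .$$
By uniqueness, they show in turn that
\begin{equation}\label{eq:excl}
a\notin S,\qquad a^2\notin P,\qquad a^4\notin S,\qquad \{a,a^4\}\not\subset P.
\end{equation}
Since $X$ is a code, $a^{36}$ is the only power of $a$ in $X$. Hence each of $a,a^2,a^3,a^4$ is uniquely a product $sp$. By \eqref{eq:excl}, the decomposition of $a$ gives $a\in P$, and that of $a^2$ gives $a^2\in S$. Then $a^3=a^2\cdot a$ shows that $a^3\notin P\cup S$. The only remaining decompositions of $a^4$ require $a^4\in S$ or $a^4\in P$, and both contradict \eqref{eq:excl}.
\end{proof}

A finite maximal code contains exactly one power of each letter, because it is complete. The next lemma is essentially due to Restivo, Salemi and Sportelli \cite{RSS}. We give the short argument in the form that we need.

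\begin{lemma}\label{le:RSS}
Let $X$ be a finite maximal code with $a^n,b\in X$, and let $L$ be the greatest length of a word of $X$. Put
$$I=\{i\bmod n: a^ib^L\in X^*\},\qquad J=\{j\bmod n: b^La^j\in X^*\}.$$
Then $I\oplus J=\Z_n$.
\end{lemma}

\begin{proof}
Let $m\geq L$. By completeness, $b^La^mb^L$ is a factor of a word of $X^*$. The factorization of that word has a cut inside, or at an end of, each of the three runs. Hence $b^ka^j,a^ib^l\in X^*$ for some $i+j=m$ and $k,l\leq L$. As $b\in X$, we may take $k=l=L$. Therefore $I+J=\Z_n$.

Suppose now that $a^ib^L,a^{i'}b^L,b^La^j,b^La^{j'}\in X^*$ and $i+j\equiv i'+j'\pmod n$. Increasing $i$ or $i'$ by a multiple of $n$, we may assume that $i+j=i'+j'$. The unique factorization of $b^La^{i+j}b^L$ then has cuts after both $b^La^j$ and $b^La^{j'}$. So $a^{|j-j'|}\in X^*$, which means that $j\equiv j'\pmod n$.
\end{proof}

Finally, we recall the divisor exclusion theorem of Sands.

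\begin{thm}\cite{Sands}\label{th:Sands}
If $I\oplus J=\Z_n$, then no nonzero element of $I-I$ has the same order as an element of $J-J$.
\end{thm}

\section{\bf Proofs of Theorems \ref{th:tiling} and \ref{th:cyclic}}

We first treat Theorem \ref{th:tiling}. Let $A=\{a,b\}$, and keep the notation \eqref{eq:tower} and \eqref{eq:G}. The set $W$ is a prefix code over $A$, the set $Y$ is a complete suffix code over $W$, the set $B$ is a code, and $Z$ is a complete suffix code over $B$. Indeed, the suffix in $Y$ of a long word over $W$ is decided by its last letter, and the suffix in $Z$ of a long word over $B$ is decided by its last two letters. Lengths are always measured over $A$. We write $j(w)\in\{0,1,2\}$ for the remainder of $|w|$ modulo $3$.

\begin{pro}\label{pr:basic}
The codes in \eqref{eq:tower} have the following properties.
\begin{enumerate}[(i)]
\item The lengths of the words of $W$, $Y$, $\Delta$ and $Z\setminus\Delta$ are congruent modulo $9$ to $2$, $4$, $6$ and $0$, respectively. Every word of $Z$ has length at least $24$, and it ends with $\omega$ if and only if it belongs to $\Delta$.
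\item $A^*\omega\subset A^*a^9ba^{10}\subset W^*$ and $a^{21}ba^{18}\,W^*\subset Y^*$.
\item Every $g\in G$ has a unique expression $g=z_1\cdots z_ky$ with $z_i\in Z$ and $y\in\{\eps\}\cup Y\cup Y^2$. Moreover, $y\in Y^{j(g)}$.
\item Let $u\in W^*$ with $j(u)=0$, and let $g\in G$. Then $ug\in G$ if and only if $u\in Z^*$.
\end{enumerate}
\end{pro}

\begin{proof}
(i) A word of $W$ has $2$ or $11$ letters over $A$, and a word of $Y$ has $2$ or $11$ letters over $W$. A word of $\Delta$ has $6$ letters over $Y$, and a word of $Z\setminus\Delta$ has $9$. This gives the congruences. Words of $B^2$ have length at least $24$, while $|\omega|=23$. So whether a word of $Z$ ends with $\omega$ depends only on its last two letters over $B$, and the last assertion follows.

(ii) Apply Lemma \ref{le:sync}(i) with $(C,c,d)=(A,a,b)$, and Lemma \ref{le:sync}(ii) with $(C,c,d)=(W,aa,ab)$.

(iii) By (i), the number of letters of $g$ over $Y$ is congruent to $|g|$ modulo $3$. Hence $y$ consists of the last $j(g)$ of these letters. The $z_i$ are then determined, because $Z$ is a code.

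(iv) The condition is clearly sufficient. Suppose that $ug\in G$. Since $g,ug\in Y^*$, Lemma \ref{le:suffix}(ii) gives $u\in Y^*$, and then $u\in B^*$ because $j(u)=0$. Write $g=zy$ and $ug=z'y'$ with $z,z'\in Z^*$ and $y,y'\in Y^{j(g)}$. Both $y$ and $y'$ consist of the last $j(g)$ letters of $ug$ over $Y$. Thus $y=y'$ and $uz=z'$. Applying Lemma \ref{le:suffix}(ii) over $B$, we get $u\in Z^*$.
\end{proof}

Decoding through the successive codes gives a first supply of tiling sets.

\begin{pro}\label{pr:natural}
For every map $\kappa:S_Y\to\{0,1,2\}$, the set
$$T_\kappa=\bigcup_{s\in S_Y}s\,Y^{\kappa(s)}S_Z\subset W^*$$
is a tiling set. If $T$ is a tiling set, then so is $A^3T$.
\end{pro}

\begin{proof}
Let $w\in A^*\omega$ be long. Then $w\in W^*$ by Proposition \ref{pr:basic}(ii), so $w=sy_1\cdots y_k$ with $s\in S_Y$ and $y_i\in Y$, in a unique way. Let $y'$ be the product of the first $\kappa(s)$ of the $y_i$. Grouping the others in threes from the left, we write $w=sy'xy$ with $x\in B^*$ and $y\in\{\eps\}\cup Y\cup Y^2$. Finally, write $x=s'z$ with $s'\in S_Z$ and $z\in Z^*$. Then $w=(sy's')(zy)\in T_\kappa G$. Conversely, any decomposition of $w$ in $T_\kappa G$ provides words $s,y',s',z,y$ of this kind, and each of the above steps has a unique outcome. This proves the first assertion. The second follows by deleting the first three letters of $w$.
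\end{proof}

We now introduce the residue classes along which tiling sets will be cut. A \emph{mark} of a word $w$ is a decomposition $w=w_1w_2$ such that
$$w_1\in A^*\omega,\qquad j(w_1)=0,\qquad w_2\in G.$$
Let $N(w)$ be the number of marks of $w$, and define
\begin{equation}\label{eq:theta}
\theta(w)=|w|-6N(w)-4j(w)\pmod 9 .
\end{equation}

\begin{lemma}\label{le:theta}
Let $g\in G$.
\begin{enumerate}[(i)]
\item We have $\theta(g)=0$.
\item If $t\in W^*\cup A^3W^*$ and $j(t)=0$, then $\theta(tg)=\theta(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $g=z_1\cdots z_ky$ as in Proposition \ref{pr:basic}(iii), and let $g=w_1w_2$ be a mark. Then $w_1\in W^*$, and hence $w_1\in Z^*$, by Proposition \ref{pr:basic}(ii) and (iv). The uniqueness of the expression for $g$ shows that $w_1=z_1\cdots z_i$ for some $i\geq1$, and $z_i\in\Delta$ by Proposition \ref{pr:basic}(i). Conversely, each index $i$ with $z_i\in\Delta$ gives a mark. So $N(g)$ is the number of such indices, and Proposition \ref{pr:basic}(i) yields $|g|\equiv6N(g)+4j(g)\pmod 9$.

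(ii) Since $j(t)=0$ and $j(tg)=j(g)$, it is enough by (i) to prove that
\begin{equation}\label{eq:add}
N(tg)=N(t)+N(g).
\end{equation}
Write $t=xt'$ with $|x|\in\{0,3\}$ and $t'\in W^*$. Consider a decomposition $tg=w_1w_2$ with $w_1\in A^*\omega$ and $j(w_1)=0$. As $\omega=a^3\cdot a^9ba^{10}$, we have $w_1=xw_1'$ with $w_1'\in A^*a^9ba^{10}\subset W^*$. The words $t'$ and $w_1'$ are both prefixes of $t'g$, and $W$ is a prefix code. Hence the longer of $t$ and $w_1$ is obtained from the shorter by appending a word $u\in W^*$, and $j(u)=0$. There are two cases.

Case 1: $|w_1|\leq|t|$. Here $t=w_1u$ and $w_2=ug$. By Proposition \ref{pr:basic}(iv), applied to $g$ and to $\eps\in G$, each of the conditions $ug\in G$ and $u\in G$ is equivalent to $u\in Z^*$. So the marks of $tg$ in this case correspond bijectively to the marks of $t$.

Case 2: $|w_1|>|t|$. Here $w_1=tu$ and $g=uw_2$, with $u\neq\eps$. If $w_2\in G$, then $u\in Z^*$ by Proposition \ref{pr:basic}(iv). Thus $|u|\geq24$, so $u$ itself ends with $\omega$, and $g=uw_2$ is a mark of $g$. Conversely, every mark $g=uw_2$ gives the mark $(tu)w_2$ of $tg$. So the marks of $tg$ in this case correspond bijectively to the marks of $g$.

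Adding the two cases gives \eqref{eq:add}.
\end{proof}

For $s\in S_Y$, let $\kappa(s)\in\{0,1,2\}$ be determined by $|s|+\kappa(s)\equiv0\pmod3$. With this choice, put
$$T^{(0)}=T_\kappa,\qquad T^{(1)}=A^3T_\kappa .$$
Both are tiling sets by Proposition \ref{pr:natural}. Their elements $t$ lie in $W^*\cup A^3W^*$ and satisfy $j(t)=0$, so that $\theta(t)\in\{0,3,6\}$. The next lemma is our counterpart of \cite[Lemma 3.5]{CLW}.

\begin{lemma}\label{le:select}
For each $r\in\{0,3,6\}$, let $i_r\in\{0,1\}$ be arbitrary. Then
$$T=\bigcup_{r\in\{0,3,6\}}\bigl\{t\in T^{(i_r)}:\theta(t)=r\bigr\}$$
is a tiling set.
\end{lemma}

\begin{proof}
Let $w\in A^*\omega$ be long, and put $r=\theta(w)$. By Lemma \ref{le:theta}(ii), every decomposition $w=tg$ with $t\in T^{(0)}\cup T^{(1)}$ and $g\in G$ satisfies $\theta(t)=r$. In particular, $r\in\{0,3,6\}$. It follows that the decompositions of $w$ in $TG$ are exactly its decompositions in $T^{(i_r)}G$, and there is exactly one of these.
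\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tiling}]
Let $T_1=S_YS_Z$. It is a tiling set by Proposition \ref{pr:natural}, applied to the zero map. It contains $\eps$ and $a^2$, since $\eps,aa\in S_Y$ and $\eps\in S_Z$.

Let $T_2$ be the tiling set of Lemma \ref{le:select} for the choice $i_0=i_6=0$ and $i_3=1$. We have $\eps\in T^{(0)}$ and $a^3\in T^{(1)}$. Neither word has a mark, so $\theta(\eps)=0$ and $\theta(a^3)=3$. Therefore $\eps,a^3\in T_2$.
\end{proof}

We turn to Theorem \ref{th:cyclic}. Write $\Z_n=H\times K$, where $H$ is cyclic of order $2^k\geq2$ and $K$ has odd order. For $x\in K$, we call $H\times\{x\}$ the \emph{line} over $x$. Given $I\oplus J=\Z_n$, the \emph{type} of a point $i+j$, with $i\in I$ and $j\in J$, is the pair of parities $(i\bmod2,\,j\bmod2)$. The following lemma is a version of the splitting lemma of {\L}aba and Londner, see \cite[Section 4]{LL}.

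\begin{lemma}\label{le:split}
Exactly two types occur on each line, each at $2^{k-1}$ points. They are either $(0,\delta)$ and $(1,\delta)$, or $(\delta,0)$ and $(\delta,1)$, for some $\delta\in\{0,1\}$.
\end{lemma}

\begin{proof}
Let $i+j$ and $i'+j'$ lie on the same line. Then $i-i'$ and $j-j'$ have opposite components in $K$. If both were odd, their components in $H$ would both have order $2^k$, so they would be nonzero elements of the same order. This contradicts Theorem \ref{th:Sands}. Hence two types on a line never differ in both coordinates. It follows that the $2^{k-1}$ even points of the line all have the same type, that the same holds for the odd points, and that these two types differ in exactly one coordinate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cyclic}]
We work in the group ring $\Z[K]$, and identify a subset of $K$ with the sum of its elements. Let $E_\delta$ be the set of $x\in K$ whose line carries the types $(0,\delta)$ and $(1,\delta)$. Let $F_\delta$ be the set of $x$ whose line carries $(\delta,0)$ and $(\delta,1)$. Put $E=E_0+E_1$ and $F=F_0+F_1$. By Lemma \ref{le:split}, $E+F=K$.

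Let $\bar I_\delta,\bar J_\delta\in\Z[K]$ be the projections of $I_\delta,J_\delta$ to $K$, counted with multiplicity. The coefficient of $x$ in $\bar I_\delta\bar J_{\delta'}$ is the number of points of type $(\delta,\delta')$ on the line over $x$. Hence
$$\bar I_\delta\bar J_{\delta'}=2^{k-1}(E_{\delta'}+F_\delta).$$
We substitute this into the identity
$$\bigl[(\bar I_0+\bar I_1)\bar J_0\bigr]\bigl[\bar I_0(\bar J_0+\bar J_1)\bigr]=\bigl[\bar I_0\bar J_0\bigr]\bigl[(\bar I_0+\bar I_1)(\bar J_0+\bar J_1)\bigr]$$
and cancel $2^{2k-2}$. The result is
$$(2E_0+F)(E+2F_0)=2(E_0+F_0)(E+F).$$
Thus $EF\equiv0\pmod2$, and so $E^2\equiv EK=(\#E)K\pmod2$. On the other hand, $E^2$ is congruent modulo $2$ to the image of the set $E$ under the bijection $x\mapsto2x$ of $K$. Therefore $E=\emptyset$ or $E=K$.

Interchanging $I$ and $J$ interchanges $E$ and $F$, so we may assume that $E=K$. Then $I+J_1=H\times E_1$ is invariant under translation by $H$. For $h\in H$, the translates of $I$ by $J_1+h$ therefore tile the same set as its translates by $J_1$. This proves the theorem.
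\end{proof}

\section{\bf Proofs of Theorems \ref{th:main} and \ref{th:main2}}

To insert the tiling sets of Theorem \ref{th:tiling} into the decomposition of $G$, we need words that remain in $G$ however they are continued in $W^*$. Let $A=\{a,b\}$, let $v$ be given by \eqref{eq:v}, and put
$$U=\{av,\ a^2v,\ a^6v\}.$$
No word of $U$ is a prefix of another.

\begin{lemma}\label{le:full}
We have $UW^*\subset G$.
\end{lemma}

\begin{proof}
The words $e=a^4$, $f=a^2ba^{10}$ and $aba^2$ belong to $Y$. Each word of $U$ has the form $y\,f^3e^3f^3\,a^{21}ba^{18}$, where $y$ is one of
$$aba^{18}=(aba^2)e^4\in Y^5,\qquad a^2ba^{18}=fe^2\in Y^3,\qquad a^6ba^{18}=efe^2\in Y^4 .$$
By Proposition \ref{pr:basic}(ii), it suffices to show that $yf^3e^3f^3Y^*\subset G$.

Let $y\in Y^{3+l}$, where $l\in\{0,1,2\}$. Grouping the letters over $Y$ in threes from the left, we get
$$yf^3e^3f^3=\beta_1\beta_2\beta_3\beta_4\,f^{\,l},\qquad\beta_i\in B.$$
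For each value of $l$, the block $\beta_2$ ends with a letter of the first run $f^3$, the block $\beta_3$ ends with a letter of $e^3$, and $\beta_4$ ends with a letter of the second run $f^3$. Each of these six letters $f$ is preceded by $a^{10}$, and $a^{10}f=\omega$. So $\beta_1\beta_2$ and $\beta_3\beta_4$, which have length at least $24$, end with $\omega$. In contrast, $\beta_2\beta_3$ ends with $a^{14}$, and hence not with $\omega$. Consequently,
\begin{equation}\label{eq:three}
\beta_1\beta_2\in Z,\qquad\beta_1\beta_2\beta_3\in Z,\qquad\beta_1\beta_2\beta_3\beta_4\in Z^2 .
\end{equation}
Let $x\in B^*$, and decode $\beta_1\beta_2\beta_3\beta_4x$ from right to left with the suffix code $Z$. Since words of $Z$ have at most three letters over $B$, there is a cut immediately after $\beta_4$, $\beta_3$ or $\beta_2$. In each case \eqref{eq:three} shows that $\beta_1\beta_2\beta_3\beta_4x\in Z^*$. As $f^{\,l}Y^*\subset B^*(\{\eps\}\cup Y\cup Y^2)$, the lemma follows.
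\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{le:obstruction}, we only have to construct a finite maximal code containing the words \eqref{eq:six}. Assume first that $A=\{a,b\}$.

Let $Z'$ be the set of products $z_1\cdots z_k$, with $k\geq1$ and $z_i\in Z$, such that $z_1\cdots z_{k-1}$ is a proper prefix of some word of $U$ while $z_1\cdots z_k$ is not. This set is finite, and $Z'G\subset G$. By Proposition \ref{pr:basic}(iii), every sufficiently long word of $G$ has exactly one decomposition in $Z'G$. With $T_1$ and $T_2$ from Theorem \ref{th:tiling}, define
\begin{equation}\label{eq:X}
X=(Z'\setminus UA^*)\ \cup\ av\,T_1\ \cup\ a^2v\,T_2\ \cup\ a^6v\,T_1 .
\end{equation}
This is a finite set of nonempty words. It contains $a^{36}$, because $a^{36}\in Z$ is not a prefix of any word of $U$ and does not lie in $UA^*$. It contains the other five words in \eqref{eq:six} by Theorem \ref{th:tiling}. We show in three steps that $X$ is a maximal code.

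\smallskip
{\bf Step 1.} We claim that there is $L$ such that, for all $w\in A^*\omega$ with $|w|\geq L$,
\begin{equation}\label{eq:count}
\#\{(x,g)\in X\times G: w=xg\}=\begin{cases}1,& w\in G,\\ 0,& w\notin G.\end{cases}
\end{equation}

If $w$ has no prefix in $U$, then its decompositions in $XG$ are the same as its decompositions in $Z'G$, and \eqref{eq:count} holds once $w$ is long enough.

Suppose instead that $w=uw'$ with $u\in U$. If $w$ is long, then $w'\in A^*\omega\subset W^*$, so $w\in G$ by Lemma \ref{le:full}. A prefix of $w$ is either a proper prefix of $u$ or an element of $uA^*$, and therefore does not belong to $Z'\setminus UA^*$. Hence the decompositions of $w$ in $XG$ correspond to the decompositions of $w'$ in $T_iG$, where $T_i$ is the tiling set attached to $u$ in \eqref{eq:X}. There is exactly one of these once $w$ is long enough, and the claim follows.

Enlarging $L$, we assume that $L\geq|x|+|\omega|$ for all $x\in X$.

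\smallskip
{\bf Step 2.} The set $X$ is a code. Let $g=av\,a^L\omega$, which lies in $G$ by Lemma \ref{le:full}. By \eqref{eq:count} and induction, $X^*g\subset G$. Suppose that $x_1\cdots x_k=x_1'\cdots x_l'$, with $k,l\geq1$ and all factors in $X$. Then
$$x_1\cdot(x_2\cdots x_kg)=x_1'\cdot(x_2'\cdots x_l'g)$$
are two decompositions in $XG$ of the same word, so $x_1=x_1'$ by \eqref{eq:count}. We cancel this factor and repeat, and conclude that the two factorizations coincide.

\smallskip
{\bf Step 3.} The code $X$ is complete. Let $w$ be any word, and put $g_0=av\,w\,a^L\omega$. Then $g_0\in G\cap A^*\omega$ by Lemma \ref{le:full}. Whenever $g_i\in G\cap A^*\omega$ has length at least $L$, \eqref{eq:count} gives $g_i=x_{i+1}g_{i+1}$ with $x_{i+1}\in X$ and $g_{i+1}\in G\cap A^*\omega$. The process ends with $g_0=x_1\cdots x_mg_m$ and $|g_m|<L$. Hence $w$ is a factor of $x_1\cdots x_m$. By Theorem \ref{th:complete}, $X$ is maximal.

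\smallskip
Finally, for a larger alphabet $A$, let $\pi:A^*\to\{a,b\}^*$ be the morphism that fixes $a$ and sends every other letter to $b$. It is surjective and preserves lengths, so $\pi^{-1}(X)$ is a finite complete code over $A$. This code contains $X$, and it is maximal by Theorem \ref{th:complete}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
Suppose that a finite maximal code $X$ contains $b$, $ba$, $ba^7$, $a^3b$ and $a^8b$, and let $a^n\in X$. Then $n\nmid8$ and $n\nmid6$, since otherwise $a^8b=a^8\cdot b$ or $ba^7=ba\cdot a^6$ would have two factorizations. Lemma \ref{le:RSS} gives $I\oplus J=\Z_n$ with
$$0,3,8\in I\qquad\text{and}\qquad0,1,7\in J.$$
If $n$ were odd, then $8\in I-I$ and $1\in J-J$ would be nonzero elements of the same order, contrary to Theorem \ref{th:Sands}. So $n$ is even. Write $\Z_n=H\times K$ as in Section 3, with an integer $m$ corresponding to $(m,m)$. Multiplication by $2$ preserves orders in $K$. By Theorem \ref{th:cyclic}, one of the following cases occurs.

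Case 1: The odd part of $J$ may be translated by any element of $H$. Translating it by $(7,0)$, we obtain a complement of $I$ that contains $(0,0)$ and $(8,1)$. But $(8,1)$ has the same order as the nonzero element $(8,8)\in I-I$.

Case 2: The odd part of $I$ may be translated by any element of $H$. Translating it by $(3,0)$, we obtain a complement of $J$ that contains $(0,0)$ and $(6,3)$. But $(6,3)$ has the same order as the nonzero element $(6,6)=(7,7)-(1,1)\in J-J$.

Both cases contradict Theorem \ref{th:Sands}. Since the five words belong to \eqref{eq:shor}, the theorem is proved.
\end{proof}

The next example displays the arithmetic behind Theorem \ref{th:main}.

\begin{ex}
The powers of $a$ in $T_1$ and $T_2$ have the exponents
$$J^{(1)}=\{0,2,12,14,24,26\}\qquad\text{and}\qquad J^{(2)}=\{0,3,6,18,21,24\},$$
respectively. Both sets are complements in $\Z_{36}$ of $I=\{1,2,6,10,29,33\}$.
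\end{ex}

\begin{proof}
We have $S_Y\cap a^*=\{\eps,a^2\}$, $Y\cap a^*=\{a^4\}$ and $S_Z\cap a^*=\{\eps,a^{12},a^{24}\}$, which gives $J^{(1)}$. The exponents occurring in $T^{(0)}$ and $T^{(1)}$ are $0,6,\ldots,30$ and $3,9,\ldots,33$, and $\theta(a^m)=m\bmod9$ for these $m$. So the selection defining $T_2$ replaces $12$ and $30$ by $3$ and $21$, which gives $J^{(2)}$. Listing the $36$ sums in each case verifies the last assertion.
\end{proof}

One set with two complements lying in different subgroups is the pattern behind the nonperiodic factorizations of de Bruijn \cite{dB}. What is new in Theorem \ref{th:main} is that both complements occur in one finite maximal code.

Our results do not settle the weaker conjecture of Perrin and Sch\"utzenberger, see \cite{PS} and \cite[Chapter 14]{BPR}.

\medskip
{\bf (Qu 3):} Is every finite maximal code commutatively prefix?
\medskip

Theorem \ref{th:main} shows that a positive answer cannot be reached through positive factorizations, and Theorem \ref{th:main2} shows that a negative answer cannot be reached by completing Shor's code. We do not know whether the code \eqref{eq:X} is commutatively prefix.

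\begin{thebibliography}{99}

\bibitem{BPR} J. Berstel, D. Perrin and C. Reutenauer, \emph{Codes and Automata}, Encyclopedia Math. Appl. 129, Cambridge Univ. Press, 2010.

\bibitem{dB} N. G. de Bruijn, On the factorization of cyclic groups, \emph{Indag. Math.} 15 (1953), 370--377.

\bibitem{CLW} M.-L. Chen, J.-C. Liu and Z.-Y. Wang, Fourier bases of a class of planar self-affine measures, arXiv:2212.07577.

\bibitem{Cor19} C. Cordero, A note with computer exploration on the triangle conjecture, in: \emph{Language and Automata Theory and Applications (LATA 2019)}, Lecture Notes in Comput. Sci., Springer, 2019.

\bibitem{Cor23} C. Cordero, Factorizations of cyclic groups and bayonet codes, preprint, 2023.

\bibitem{DF93} C. De Felice, A partial result about the factorization conjecture for finite variable-length codes, \emph{Discrete Math.} 122 (1993), 137--152.

\bibitem{DF96} C. De Felice, An application of Haj\'os factorizations to variable-length codes, \emph{Theoret. Comput. Sci.} 164 (1996), 223--252.

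\bibitem{DFR} C. De Felice and C. Reutenauer, Solution partielle de la conjecture de factorisation des codes, \emph{C. R. Acad. Sci. Paris} 302 (1986), 169--170.

\bibitem{DL} Q.-R. Deng and M.-T. Li, Spectrality of Moran-type self-similar measures on $\mathbb{R}$, \emph{J. Math. Anal. Appl.} 506 (2022), 125547.

\bibitem{KR} M. Krasner and B. Ranulac, Sur une propri\'et\'e des polyn\^omes de la division du cercle, \emph{C. R. Acad. Sci. Paris} 204 (1937), 397--399.

\bibitem{LL} I. {\L}aba and I. Londner, The Coven--Meyerowitz tiling conditions for 3 prime factors: the even case, \emph{Res. Math. Sci.} 12 (2025), Article 43.

\bibitem{Lam} N. H. Lam, Haj\'os factorizations and completion of codes, \emph{Theoret. Comput. Sci.} 182 (1997), 245--256.

\bibitem{PS} D. Perrin and M.-P. Sch\"utzenberger, A conjecture on sets of differences of integer pairs, \emph{J. Combin. Theory Ser. B} 30 (1981), 91--93.

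\bibitem{Pra} J. Prajapati, Coven--Meyerowitz T2 necessity through coprime stripe collapse, arXiv:2609.22280.

\bibitem{Res} A. Restivo, On codes having no finite completions, \emph{Discrete Math.} 17 (1977), 309--316.

\bibitem{RSS} A. Restivo, S. Salemi and T. Sportelli, Completing codes, \emph{RAIRO Inform. Th\'eor. Appl.} 23 (1989), 135--147.

\bibitem{Reu} C. Reutenauer, Noncommutative factorization of variable-length codes, \emph{J. Pure Appl. Algebra} 36 (1985), 167--186.

\bibitem{Sands} A. D. Sands, On Keller's conjecture for certain cyclic groups, \emph{Proc. Edinburgh Math. Soc.} (2) 22 (1979), 17--21.

\bibitem{Sch} M.-P. Sch\"utzenberger, Sur certains sous-mono\"ides libres, \emph{Bull. Soc. Math. France} 93 (1965), 209--223.

\bibitem{Shor} P. W. Shor, A counterexample to the triangle conjecture, \emph{J. Combin. Theory Ser. A} 38 (1985), 110--112.

\bibitem{ZS} L. Zhang and K.-P. Shum, Finite maximal codes and triangle conjecture, \emph{Discrete Math.} 340 (2017), 541--549.

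\end{thebibliography}

\end{document}
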